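\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{MainThm}{Theorem}
\renewcommand{\theMainThm}{\Alph{MainThm}}
\newtheorem{MainCor}[MainThm]{Corollary}
\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{remark}
\newtheorem{rems}[equation]{Remarks}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\HP}{\mathbb{HP}}
\newcommand{\Rp}{\mathcal{R}^+}
\newcommand{\M}{\mathsf{M}}
\newcommand{\MT}{\mathsf{MTSpin}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\uE}{\underline{E}}
\DeclareMathOperator{\inddiff}{inddiff}
\DeclareMathOperator{\scal}{scal}
\DeclareMathOperator{\im}{Im}

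\title[Positive scalar curvature and the assembly map]{Positive scalar curvature and the Baum--Connes assembly map in a fixed dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $W$ be a compact spin manifold of dimension at least $22$, with fundamental group $G$ and a metric of positive scalar curvature. We show that every class in the image of the Baum--Connes assembly map, multiplied by a large power of the Bott class, is the secondary index of a sphere of positive scalar curvature metrics on $W$. The statement is integral, $G$ may have torsion, and $W$ is not stabilised. For the Novikov assembly map we prove this from dimension $6$ on, in an explicit range. We also show that the secondary index can fail to be surjective in low degrees, even for free abelian groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of results}

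Let $W$ be a compact spin manifold of dimension $d$ and let $g$ be a metric of positive scalar curvature (psc) on its possibly empty boundary. Write $\Rp(W)_g$ for the space of psc metrics on $W$ which equal $g+dt^2$ on a collar. A map $f:W\to BG$ and a base point $h_0$ determine the secondary Rosenberg index, or index difference,
\[
\inddiff:\pi_k(\Rp(W)_g,h_0)\longrightarrow KO_{n}(C^*G),\qquad n=k+d+1 .
\]
We study its image, which we denote by $\im_n(W,h_0)$. Here $C^*G$ is the maximal real group $C^*$-algebra; our existence results imply the corresponding ones for the reduced algebra $C^*_rG$. We call $(W,f,h_0)$ \emph{admissible} if $W$ is connected and $\pi_1(f)$ is split surjective.

Put $\M_d=\Sigma^d\MT(d)$. Let $\lambda:\M_d\to KO$ be the Atiyah--Bott--Shapiro map and let $\nu:KO\wedge BG_+\to KO(C^*G)$ be the Novikov assembly map. For admissible data with $d\geq6$, Ebert and Randal-Williams construct a pointed map
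\begin{equation}\label{eq:Psi}
\Psi:\Omega^{\infty+d+1}(\M_d\wedge BG_+)\longrightarrow\Rp(W)_g
\quad\text{with}\quad \inddiff\circ\Psi\simeq\Omega^{\infty+d+1}(\nu\lambda).
\end{equation}
This is \cite[Theorem A]{ERW1} for even $d$, and \cite[\S8]{ERW2} in general. For torsionfree groups satisfying the Baum--Connes conjecture they deduce that $\inddiff$ is surjective in two weakened senses: after multiplying $W$ by arbitrarily many Bott manifolds, or rationally in a range \cite[Theorems B and C]{ERW1}.

Our main result replaces $\M_d$ by $KO$ itself, and $\nu$ by the Baum--Connes assembly map $\mu:KO_*^G(\uE G)\to KO_*(C^*G)$. Let $\beta\in KO_8$ be the Bott class.

\begin{MainThm}\label{thm:A}
Let $(W,f,h_0)$ be admissible with $d\geq22$, and let $x\in KO^G_n(\uE G)$. Then $\beta^j\mu(x)\in\im_{n+8j}(W,h_0)$ for all sufficiently large $j$.
\end{MainThm}

No hypothesis on $G$ is made. For classes which come from $BG$ we can be more precise.

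\begin{MainThm}\label{thm:B}
Let $(W,f,h_0)$ be admissible with $d\geq6$, and let $X\to BG$ be a map from a $q$-dimensional CW complex. Then $\nu(KO_n(X))\subset\im_n(W,h_0)$ for all $n\geq\max(2q+4,d+1)$.
\end{MainThm}

\begin{rems}\mbox{}
\begin{enumerate}[(i)]
\item For $G=1$, the map \eqref{eq:Psi} and partial integral results are due to Botvinnik, Ebert and Randal-Williams \cite{BERW}. Perlmutter \cite{Pe} also treats simply connected $5$-manifolds. Frenck and Hertl \cite{FH} detect classes in the image of $\Psi$ without index theory.
\item Classes outside the image of $\nu$ are constructed in \cite{BG,BZ,XYZ}. These results concern $\pi_0$ and are rational in nature.
\item Unlike \eqref{eq:Psi}, which we use, Theorems \ref{thm:A} and \ref{thm:B} are statements about homotopy groups. The bound $22=8+8+6$ comes from the proof, and we do not expect it to be optimal.
\end{enumerate}
\end{rems}

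\subsection{Applications}

If $\uE G$ has a cocompact model, then each $KO^G_n(\uE G)$ is finitely generated. The two theorems therefore give the following.

\begin{MainCor}\label{cor:C}
Let $(W,f,h_0)$ be admissible and assume that $G$ satisfies the Baum--Connes conjecture. Then
\[
\inddiff:\pi_k(\Rp(W)_g,h_0)\longrightarrow KO_{k+d+1}(C^*_rG)
\]
is surjective in each of the following cases:
\begin{enumerate}[(i)]
\item $d\geq22$, $\uE G$ has a cocompact model, and $k$ is sufficiently large;
\item $d\geq6$, $BG$ has a $q$-dimensional model, and $k\geq 2q+3-d$.
\end{enumerate}
\end{MainCor}

Part (i) applies to all finite, virtually polycyclic and hyperbolic groups. Part (ii) gives surjectivity on all homotopy groups once $d\geq2q+3$.

\subsection{The failure of surjectivity in low degrees}

One would like to drop the condition on $k$, but this is not possible in general. Recall that
\[
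KO_n(C^*\Z^N)\cong KO_n(T^N)=\bigoplus_{I\subset\{1,\dots,N\}}KO_{n-|I|}.
\]

\begin{MainThm}\label{thm:D}
Let $G=\Z^N$, let $(W,f,h_0)$ be admissible, and let $n>d\geq6$. Then $\im_n(W,h_0)$ contains the sum of the terms with $|I|\leq n$. If $n\leq12$ it is equal to this sum, so that $\inddiff$ is surjective in degree $n$ if and only if $N\leq n+3$.
\end{MainThm}

The bound $n\le12$ comes from the regularity theory of minimal hypersurfaces. Theorem \ref{thm:D} raises the question of whether, for torsionfree $G$, the image of $\inddiff$ is exactly that of $ko_n(BG)$. We have not been able to decide this.

\subsection{Outline of the proof of Theorem \ref{thm:A}}

In Section \ref{sec:M4} we show that $KO$-homology classes of high degree lift to $\M_4$, which gives Theorem \ref{thm:B}. Section \ref{sec:psc} contains the geometric constructions. In Section \ref{sec:proof} we prove Theorem \ref{thm:A}, working modulo one prime $p$ at a time.

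The classes associated with elements of $p$-power order come from $KO_*(BG;\Z/p)$, and so from families of metrics over Moore spaces. We show that the restrictions of these families to the bottom cell are represented by bundles of lens spaces. They are therefore nullhomotopic, and the families descend to spheres. Elements of order prime to $p$ are reached by a twisted product with the fourth power of an algebraic curve. Leary's version of the Kan--Thurston theorem then allows us to pass from congruences to equalities.

The use of lens space bundles goes back to Botvinnik, Gilkey and Stolz \cite{BGS} and to Stolz's work on the stable Gromov--Lawson--Rosenberg conjecture \cite{St}; see also \cite[Appendix D]{MWXYZ}. What matters here is that their fibres have bounded dimension. Theorem \ref{thm:D} is proved in Section \ref{sec:torus} by the descent method of Schoen and Yau \cite{SY}, which was applied to psc bordism in \cite{BK}.

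\section{The spectrum $\MT(4)$ and real $K$-theory}\label{sec:M4}

\subsection{An arithmetic lemma}

Put $s(x)=2\sinh(x/2)$, and let $\cA_r(x,y)$ be the homogeneous part of degree $r$ of $xy/(s(x)s(y))$. Its coefficients are products of two Bernoulli numbers and elementary factors, and are $p$-integral if $r<p-1$. Common divisors of such products appear in \cite[\S5]{BERW}. The first step below is the standard cocycle relation for cones; for its use in nonvanishing results modulo $p$ compare \cite{Ste}.

\begin{lem}\label{lem:arith}
Let $p$ be a prime and let $r$ be even with $4\leq r\leq p-3$. Then $\cA_r\not\equiv0\pmod p$.
\end{lem}

\begin{proof}
Suppose that $\cA_r\equiv0$.

\emph{Step 1.} Let $\Lambda=\Z x\oplus\Z y$ and $O=x+y+2\Lambda$. Call a primitive vector \emph{good} if it does not lie in $O$. The line through a good vector misses $O$. For good $u,v$ let
\[
F(u,v)=\operatorname{sign}\det(u,v)\sum_{w\in O\,\cap\,\mathrm{cone}(u,v)}e^{w/2},
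\]
a rational function of $e^{x/2}$ and $e^{y/2}$. The rational function of a half-plane is zero, so $F(u,v)+F(v,w)=F(u,w)$. If $u,v$ is a basis of $\Lambda$, then $u+v\in O$ and $F(u,v)=\pm1/(s(u)s(v))$.

By the Euclidean algorithm with even quotients, any two good vectors are joined by a chain of good vectors $u_i$ in which neighbours form a basis. Hence the degree $r$ part of $uvF(u,v)$, which is a polynomial, equals $uv\sum\pm\cA_r(u_i,u_{i+1})/(u_iu_{i+1})$. By Gauss's lemma it vanishes modulo $p$.

Take $u=px-cy$ and $v=y$, with $c$ even and prime to $p$. Write $\langle k\rangle$ for the residue of $k$ in $(-p/2,p/2)$, and put $l_c(k)=(\langle ck\rangle-c\langle k\rangle)/p$. Listing the points of $\Lambda$ in the centred parallelogram with sides $u,v$ gives
\[
uvF(u,v)=\frac{uv}{s(u)s(v)}\sum_{|k|<p/2}e^{kx+l_c(k)y}.
\]
Modulo $p$ and up to degree $r$, the first factor is an even series in $y$ alone with constant term $1$. Since $\sum_kk^{r-2}\equiv0$, the coefficients of $x^{r-1}y$ and $x^{r-2}y^2$ give
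\begin{equation}\label{eq:sums}
\sum_kk^{r-1}l_c(k)\equiv0,\qquad\sum_kk^{r-2}l_c(k)^2\equiv0\pmod p .
\end{equation}

\emph{Step 2.} Let $\omega$ be the Teichm\"uller character. Expand the odd $\F_p$-valued function $(\langle k\rangle-\omega(k))/p$ on $\F_p^\times$ as $\sum g_ik^i$, where $i$ runs over the odd classes modulo $p-1$. Then
\[
l_c(k)\equiv e_ck+\sum_ig_i(c^i-c)k^i,\qquad e_c=(\omega(c)-c)/p .
\]
The first relation in \eqref{eq:sums} gives $g_{1-r}=0$. The second then reads
\[
\sum_{i+i'=2-r}g_ig_{i'}\,(c^{2-r}+c^2-c^{i+1}-c^{i'+1})=0\quad\text{for all }c\in\F_p^\times .
\]
By independence of characters, $g_ig_{2-r-i}=0$ for $i\neq1,1-r$. So every orbit of the involution $i\mapsto2-r-i$ contains some $i\neq1$ with $g_i=0$. There are thus at least $(p-1)/4$ such $i$.

\emph{Step 3.} We have $\langle k\rangle/p=\bar B_1(2k/p)-\bar B_1(k/p)$, where $\bar B_1$ is the sawtooth function. It follows that $-g_i\equiv(2^i-1)B_{1,\omega^{-i}}$ for $i\neq1$. The order of $2$ in $\F_p^\times$ exceeds $\log_2p$, so at most $\frac{p-1}4\log_p4$ odd classes satisfy $2^i=1$.

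The relative class number of $\Q(\zeta_p)$ is $h^-=2p\prod_{\psi\text{ odd}}(-\frac12B_{1,\psi})$. Here $pB_{1,\omega^{-1}}$ is a $p$-adic unit and the other $B_{1,\psi}$ are $p$-integral \cite[Chapters 4 and 5]{Wa}. So at most $\log_ph^-$ of them are divisible by $p$. By Parseval's identity the mean of $|\frac12B_{1,\psi}|^2$ is $(p-1)(p-2)/(24p)$, which gives the classical bound $h^-\leq2p(p/24)^{(p-1)/4}$. The number of $i\neq1$ with $g_i=0$ is therefore at most
\[
\tfrac{p-1}4-\log_p\bigl(6^{(p-1)/4}/(2p)\bigr).
\]
As $p\geq7$, this is less than $(p-1)/4$, a contradiction.
\end{proof}

\subsection{Lifting quaternionic vector bundles}

\begin{prop}\label{prop:lift}
For every finite complex $B$, the map $\lambda:\M_4^{-4}(B)\to KO^{-4}(B)=KSp(B)$ is surjective.
\end{prop}

\begin{proof}
By the splitting theorem of Segal and Becker \cite{Se,Be}, every class in $KSp(B)$ is the pullback of the tautological bundle $H$ along a stable map $B_+\to\HP^N_+$. It therefore suffices to lift $H\in KSp(\HP^N)$, and we may localise at a prime $p$.

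For $\xi\in KSp(\HP^N)_{(p)}$ write $\operatorname{ch}\xi=\sum_j\delta_j(\xi)\,2x^{2j}/(2j)!$, where $\pm x$ are the Chern roots of $H$. The map $\delta=(\delta_0,\dots,\delta_N)$ is injective and $\delta(H)=(1,\dots,1)$. By the splitting theorem, its image is the ring $R\subset\Z_{(p)}^{N+1}$ of maps induced on homology by $p$-local stable self-maps of $\HP^N_+$. The classes which lift form an ideal of $R$. Every maximal ideal of $R$ is the restriction of one of $\Z_{(p)}^{N+1}$, because this extension is integral. So it suffices to find, for each $j$, a class $\xi$ which lifts and for which $\delta_j(\xi)$ is a unit.

We compare Thom spectra along a fibre homotopy equivalence, in the manner of \cite{MS}. For odd $p$ let $P=\CP^\infty$, $V=L\oplus L$ and $V'=L^a\oplus L^b$, where $a,b>0$ are odd and prime to $p$. For $p=2$ let $P=\HP^\infty$, $V=H$ and $a=b=3$, and let $V'$ be the pullback of $H$ along Sullivan's self-map of degree $9$. In both cases there is a fibrewise map $S(V)\to S(V')$ of degree $ab$. Dualising and rescaling gives a $p$-local equivalence $P^{-V}\simeq P^{-V'}$ which preserves the cohomological Thom classes.

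Both spectra map to $\MT(4)$. Consider the difference of the two maps and the cofibre sequence
\[
S(V)^{-V}\longrightarrow P^{-V}\longrightarrow\Sigma^\infty P_+ .
\]
The first term is $S^{-4}$ for $p=2$, and has cells in dimensions $-4$ and $-2$ for odd $p$. The Thom class detects $\pi_{-4}\MT(4)=\Z$, and $\pi_{-2}\MT(4)=\Z/2$. Hence the difference factors through $\Sigma^\infty P_+$. Up to sign, the resulting $K$-theory class has Chern character
\[
\frac{ab}{s(ax)s(bx)}-\frac1{s(x)^2}.
\]
For odd $p$ we precompose with the Becker--Gottlieb transfer of $\CP^\infty\to\HP^\infty$, which multiplies this by $2$.

Put $r=2j+2$. If $a=b$, then $\delta_j$ is a unit multiple of $(a^r-1)B_r/(2r)$. By von Staudt's theorem this is a unit if $p=2$. It is also a unit if $p$ is odd, $a$ generates $\Z_p^\times$ topologically, and $r\equiv0$ or $2\pmod{p-1}$; for $r\equiv 2$ and $p\geq5$ use Kummer's congruence.

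Otherwise $r$ is congruent modulo $p-1$ to a number in $[4,p-3]$. On a skeleton of $\CP^\infty$ our class has the form $\sum n_kL^k$ with $n_k\in\Z_{(p)}$, so $\delta_j=\sum n_kk^{2j}$. For $j>0$ its residue modulo $p$ depends only on $2j$ modulo $p-1$. We may thus assume $4\leq r\leq p-3$. Then $\delta_j$ is a unit multiple of $\cA_r(a,b)-\cA_r(1,1)$. By Lemma \ref{lem:arith}, $\cA_r$ is a nonconstant polynomial modulo $p$ of degree less than $p-1$. It is therefore not constant on $(\F_p^\times)^2$, and suitable $a,b$ exist.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

Let $Y_m=\#^m(S^2\times S^2)$ and $\cM_m=B\mathrm{Diff}(Y_m,D^4)$. The Pontrjagin--Thom construction gives a map $\Sigma^4(\cM_m)_+\to\M_4$.

\begin{cor}\label{cor:lift}
Let $Z$ be a spectrum and let $z\in KO_n(Z)$.
\begin{enumerate}[(i)]
\item If $Z$ has cells only in dimensions $0,\dots,q$ and $n\geq2q+4$, then $z$ lifts to $\pi_n(\M_4\wedge Z)$.
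\item For every large $j$ there is an $m$ such that $\beta^jz$ lifts to $\pi_{n+8j}(\Sigma^4(\cM_m)_+\wedge Z)$.
\end{enumerate}
\end{cor}

\begin{proof}
We may assume that $Z$ is finite, and regard $z$ as an element of $KO^{-4}(\Sigma^{n-4}DZ)$, where $DZ$ is the Spanier--Whitehead dual. In (i) the cells of $\Sigma^{n-4}DZ$ have dimensions in $[e,2e]$, where $e=n-4-q$. By Freudenthal's theorem it is the suspension spectrum of a finite complex $B$, and Proposition \ref{prop:lift} applies.

In (ii) the same argument applies to $\beta^jz$ with $B$ connected, and gives a pointed map $B\to\Omega_0^\infty\MT(4)$. The map $\operatorname{hocolim}_m\cM_m\to\Omega^\infty_0\MT(4)$ is a homology equivalence \cite[Theorem 1.5]{GRW}, hence a stable equivalence. So our map lifts stably to some $\cM_m$.
\end{proof}

Theorem \ref{thm:B} follows from part (i), the stabilisation map $\M_4\to\M_d$, and \eqref{eq:Psi}.

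\section{Constructions of families of psc metrics}\label{sec:psc}

\subsection{The standard component}

For a closed spin manifold $M$, the metrics $\epsilon g_{S^3}+g_M$ with $\epsilon$ small all lie in one component of $\Rp(S^3\times M)$. We call it the \emph{standard component}. For a group $\Gamma$ and $n\geq d+2$, let
\[
I^d_n(\Gamma)\subset KO_n(C^*\Gamma)
\]
consist of the index differences of spheres in standard components, for all $M^{d-3}\to B\Gamma$. This is a subgroup, by disjoint union, and it is natural in $\Gamma$.

To compute the index difference of a family over $S^k$, one extends it to a family of arbitrary metrics $(g_b)_{b\in D^{k+1}}$ and takes the class of the Dirac operators relative to $S^k$. We use the additivity theorem for this class \cite[\S5.4]{ERW1}. In particular, gluing on a fixed psc manifold preserves index differences.

A psc cobordism is \emph{right stable} if gluing it to the incoming end of any cobordism is a weak equivalence on spaces of psc metrics. \emph{Left stable} is defined dually. We need the following results from \cite{ERW1}, for a cobordism $N_0\leadsto N_1$ of dimension at least $6$.
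\begin{enumerate}[(S1)]
\item If it is $2$-connected relative to $N_1$, then every psc metric on $N_0$ extends to a right stable one (Theorem D there).
\item If it is $2$-connected relative to both ends, then right stable metrics are left stable (Theorem E there).
\end{enumerate}
The next proof follows arguments in \cite[\S4.1 and \S5.8]{ERW1}.

\begin{lem}\label{lem:transplant}
If $(W,f,h_0)$ is admissible and $d\geq6$, then $I_n^d(G)\subset\im_n(W,h_0)$.
\end{lem}

\begin{proof}
By Chernysh's theorem \cite[Theorem 3.2.3]{ERW1}, the product $h$ of a small torpedo metric with $g_M$ is right stable on $D^3\times M$. Gluing on a second copy of $h$ therefore identifies the component of $h$ with the standard component. So we may start with a family on $D^3\times M$ based at $h$.

The group $G$ is finitely presented, being a retract of $\pi_1W$. Attach $1$- and $2$-handles to $D^3\times M$ to get a connected spin manifold $V\to BG$ with fundamental group $G$. By (S1), $h$ extends to a right stable metric $h_V$, and we extend the family accordingly.

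The manifold $V$ has a handle decomposition with indices at most $d-3$. Write $V=P\cup V'$, where $P$ is the union of the handles of index at most $2$, and choose a right stable $h_P$ on $P$. Then $h_V$ is isotopic to $h_P\cup h'$ for some $h'$. The metric $h'$ is right stable because $h_P$ and $h_V$ are, and so it is left stable by (S2). Hence our family comes from one on $P$ based at $h_P$.

Finally, $P$ embeds into $W$ as a spin manifold over $BG$ by \cite[Theorem 5.8.1]{ERW1}, whose proof does not use the parity of $d$. Since $h_P$ is right stable, it extends to a metric in the component of $h_0$. All these steps preserve the index difference.
\end{proof}

\subsection{Two product constructions}

\begin{lem}\label{lem:join}
If $e\geq6$ and $8j>e$, then $\beta^jI_n^d(\Gamma)\subset I^{d+e}_{n+8j}(\Gamma)$.
\end{lem}

\begin{proof}
Represent $x\in I^d_n(\Gamma)$ by $(g_b)_{b\in D^{k+1}}$. By Theorem \ref{thm:B} for the trivial group, $\beta^j$ is represented by a family $(g'_c)_{c\in D^{l+1}}$ on $S^e$.

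On the boundary of $D^{k+1}\times D^{l+1}$, the closed set where $g_b$ is not psc is disjoint from the closed set where $g'_c$ is not psc. Choose a positive function $a(b,c)$ which is very small on the first set and very large on the second. Then $g_b+ag'_c$ is psc on the whole boundary sphere and lies in the standard component. Its Dirac operator is the graded sum of those of the two factors, so the relative index is $\pm\beta^jx$.
\end{proof}

Let $C$ be a finite normal subgroup of a group $\Delta$. Then $C^*(\Delta/C)$ is a direct factor of $C^*\Delta$. So a finite-dimensional virtual orthogonal representation $\rho$ of $\Delta$ defines a homomorphism
\[
\rho\otimes-:KO_*(C^*(\Delta/C))\longrightarrow KO_*(C^*\Delta).
\]

\begin{lem}\label{lem:flat}
Let $\Delta$ act through a finite quotient on a closed $8$-manifold $S$ and on a spin structure of $S$, with equivariant index $\rho$. Assume that $C$ acts freely outside a finite set. Then $\beta\rho\otimes I^d_n(\Delta/C)\subset I^{d+8}_{n+8}(\Delta)$.
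\end{lem}

\begin{proof}
Choose an invariant metric on $S$ which is a torpedo metric on discs around the points where $C$ does not act freely. Let $(S^\circ,g_S)$ be the complement of these discs, let $g_\partial$ be its boundary metric, and form $\hat S$ by attaching cylindrical ends. The discs and the ends have psc. Hence the Dirac operator $D_{\hat S}$ is Fredholm, and its graded kernel represents $\rho$.

Represent $x\in I^d_n(\Delta/C)$ by $(g_b)_{b\in D^{k+1}}$ on $N=S^3\times M$, with base point $b_0\in S^k$. Let $\tilde N$ be the $\Delta/C$-cover of $N$. Rescale $g_b$ by a function of $b$ which is small on $S^k$ and large where $g_b$ is not psc. We may then assume that $g_b+g_S$ is psc for $b\in S^k$, and that $g_b+g_\partial$ is psc for all $b$.

Let $S'=S^\circ\cup(\partial S^\circ\times[0,\ell])\cup S^\circ$ be the double. The group $\Delta$ acts freely and cocompactly on $\tilde N\times S'$. On the three pieces of the quotient take the metrics
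\[
g_b+g_S,\qquad g_{b(t)}+g_\partial+dt^2,\qquad g_{b_0}+g_S,
\]
where $b(t)$ moves slowly along the segment from $b$ to $b_0$ and is constant near the ends. For large $\ell$ the last two pieces are psc for all $b$. So we obtain a family over $S^k$ in the standard component.

By additivity, its index difference is the relative index of the first piece with cylindrical ends attached. The operator there is $D_b\otimes1+1\otimes D_{\hat S}$, and it is invertible on the complement of $\ker D_{\hat S}$. The index is therefore $\beta\rho\otimes x$.
\end{proof}

\subsection{Bundles of lens spaces}

We need to recall how $\Psi$ is constructed in \cite{ERW2}. Let $d\geq6$ and let $G$ be finitely presented. Let $\cP$ be the category denoted $\cP_\theta^{2,\mathrm{rst}}$ there, for $\theta:B\mathrm{Spin}(d)\times BG\to BO(d)$. Its objects are all closed psc $\theta$-manifolds of dimension $d-1$. Its morphisms are the right stable psc $\theta$-cobordisms which are $2$-connected relative to the outgoing boundary. Forgetting the metrics and applying the Pontrjagin--Thom construction gives
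\[
\Phi:B\cP\longrightarrow\Omega^{\infty+d-1}(\M_d\wedge BG_+).
\]

\begin{thm}[{Ebert--Randal-Williams \cite[\S1.2, \S6 and \S8]{ERW2}}]\label{thm:ERW}
The component $B\cP_0$ of the empty manifold is an infinite loop space, on which $\Phi$ is an infinite loop map. The map \eqref{eq:Psi} can be chosen to factor through the connecting map to $\Omega\operatorname{hofib}(\Phi)$. In particular, $\Psi_*$ vanishes on the image of $\pi_{*+2}(B\cP_0)$.
\end{thm}

For a finite group $C\subset S^1\subset Sp(1)$, left multiplication by $S^1$ on $C\backslash Sp(1)$ preserves the round metric and the left invariant framing. By a \emph{lens bundle} over $B$ we mean a bundle with such fibres and structure group $S^1$, together with a map from its total space to $B\Gamma$. The group $C$ may depend on the component of $B$. Because the fibres are framed, a lens bundle has a transfer $t:\Sigma^{\infty+3}B_+\to\Sigma^\infty B\Gamma_+$.

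\begin{prop}\label{prop:moore}
Let $y\in KO_n(B\Gamma;\Z/p)$, and assume that its Bockstein $\partial y$ lies in the image of the transfer of a lens bundle. Then for all large $j$ the class $\beta^j\nu(y)$ is the reduction of an element of $I^8_{n+8j}(\Gamma)$.
\end{prop}

\begin{proof}
All the data are carried by finite subcomplexes, so by naturality we may assume that $B$ is finite and $\Gamma$ is finitely presented. Let $Z$ be the homotopy pullback of the spectra
\[
B\Gamma_+/p\xrightarrow{\ \partial\ }\Sigma B\Gamma_+\xleftarrow{\ t\ }\Sigma^4B_+ .
\]
By hypothesis $y$ lifts to $KO_n(Z)$. Apply Corollary \ref{cor:lift}(ii) to such a lift. We obtain a class $\tilde y\in\pi_{n+8j}(\M_8\wedge B\Gamma_+;\Z/p)$ mapping to $\beta^jy$, such that $\partial\tilde y$ lies in the image of
\begin{equation}\label{eq:PT}
\Sigma^7(\cM_m\times B)_+\longrightarrow\M_8\wedge B\Gamma_+ .
\end{equation}
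This is the Pontrjagin--Thom map of a bundle with fibres $Y_m\times L$, where $L$ is a lens space. Restrict it to a finite subcomplex $T$ which carries a preimage of $\partial\tilde y$. Shrinking $L$ gives fibrewise psc product metrics, and so a map from $T$ to the space of objects of $\cP$, for $d=8$.

We claim that $T$ maps into $B\cP_0$. All psc metrics on $Y_m\times L$ which are products with a round metric on $L$ are isotopic, as one sees by shrinking $L$. So it suffices to treat one of them. For $m=0$ a torpedo metric on $D^5\times L$ is a morphism from the empty manifold. The manifold $Y_{m+1}$ arises from $Y_m$ by surgery on a circle, which has codimension $3$. We apply the construction of \cite[Lemma 3.4.1]{ERW1} to the product of the trace with $L$. It puts a product metric with a torpedo factor on $(L\times D^2)\times D^3$ and rounds the corner. The result is right stable by Chernysh's theorem for the submanifold $L\times D^2$ and by the corner rounding theorem \cite[Theorems 3.2.3 and 2.6.1]{ERW1}. Rounding only involves the two directions normal to the corner, so the outgoing metric is again a product with $L$. The claim follows by induction.

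By Theorem \ref{thm:ERW}, the map $T\to B\cP_0$ extends over $\Omega^\infty\Sigma^\infty T_+$, and the composite with $\Phi$ is induced by \eqref{eq:PT}. Hence $\Psi_*(\partial\tilde y)=0$. Here we take $W=S^3\times M^5$ with $\pi_1M=\Gamma$, and $h_0$ in the standard component.

Now regard $\tilde y$ as a map $S^{k-1}\cup_pe^k\to\Omega^{\infty+9}(\M_8\wedge B\Gamma_+)$, where $k=n+8j-9$. Its restriction to $S^{k-1}$ is $\pm\partial\tilde y$, so $\Psi\circ\tilde y$ factors through $S^k$. By \eqref{eq:Psi}, the index difference of this sphere reduces to $\pm\beta^j\nu(y)$.
\end{proof}

\section{Proof of Theorem \ref{thm:A}}\label{sec:proof}

We use the Davis--L\"uck model \cite{DL} of equivariant $K$-homology and of the assembly map, which on $E\Gamma$ is $\nu$. With maximal completions, assembly is natural for all group homomorphisms. Fix a prime $p$, and let $E_p\Gamma$ be the universal $\Gamma$-space whose stabilisers are finite $p$-groups.

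\subsection{Elements of $p$-power order}

\begin{lem}\label{lem:cyclic}
Let $C\subset S^1$ have order $N=p^s$. The transfer $KU_0(\CP^\infty)\to KU_1(BC)$ of the universal lens bundle with fibre $C\backslash Sp(1)$ is surjective.
\end{lem}

\begin{proof}
Pairing with $L^k$ identifies $KU_0(\CP^\infty)$ with the ring of integer-valued polynomials in $k$, the product being the Pontrjagin product. The Gysin sequence of the circle bundle $BC\to\CP^\infty$ identifies $KU_1(BC)$ with the cokernel of the operator $(\nabla\varphi)(k)=\varphi(k+N)-\varphi(k)$.

The total space of the lens bundle is the pullback of this circle bundle along the multiplication $S^2\times\CP^\infty\to\CP^\infty$. The spin fundamental class of $S^2$ is the polynomial $\pm k$. So the image of the transfer is the image of the ideal $(k)$. (The spin structure used here may differ from that of the framing by a line bundle pulled back from $BC$, which does not affect surjectivity.)

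Since $\nabla(k\varphi)-k\nabla\varphi=N\varphi(k+N)$, the cokernel of the transfer is killed by $N$. But $KU_1(BC)\cong(\Z/p^\infty)^{N-1}$ is divisible, so the cokernel vanishes.
\end{proof}

\begin{prop}\label{prop:ppart}
If $x\in KO^\Gamma_n(E_p\Gamma)$, then $\beta^j\mu(x)\in I^8_{n+8j}(\Gamma)+p\,KO_{n+8j}(C^*\Gamma)$ for all large $j$.
\end{prop}

\begin{proof}
For a finite $p$-group $P$, the map $KO\wedge BP_+\to KO(C^*P)$ is a mod $p$ equivalence. The complex case is the dual of Atiyah's completion theorem \cite{Gr}, and the real case follows because $KU=KO/\eta$ with $\eta$ nilpotent. By induction over cells,
\[
\iota:KO_*(B\Gamma)\longrightarrow KO^\Gamma_*(E_p\Gamma)
\]
is an isomorphism with $\Z/p$-coefficients. Let $y\in KO_n(B\Gamma;\Z/p)$ correspond to the reduction of $x$. Then $\partial y$ is a $p$-torsion element of $\ker\iota$.

For each cyclic $p$-subgroup $C\subset\Gamma$ with centraliser $Z_C$, multiplication is a homomorphism $C\times Z_C\to\Gamma$. These define a lens bundle over $\coprod_C\CP^\infty\times BZ_C$. By Proposition \ref{prop:moore} it suffices to show that, after localising at $p$, the image of its transfer contains $\ker\iota$.

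The relative groups of $\iota$, localised at $p$, are $\Q$-vector spaces. Hence $\ker\iota$ is divisible. So each of its elements is twice another one, and is thus the realification of an element of the corresponding kernel in $KU$-homology. It remains to treat this complex kernel.

Put $\mathcal T_*(\Gamma)=KU_*^\Gamma(E_p\Gamma,E\Gamma)_{(p)}$. By the equivariant Chern character \cite{Lu}, $KU_*(B\Gamma)\otimes\Q$ injects into $KU^\Gamma_*(E_p\Gamma)\otimes\Q$, and the latter is spanned by the images of the groups $R(C)\otimes KU_*(BZ_C)$. Therefore $\mathcal T_*(\Gamma)$ is the sum of the images of the $\Q$-vector spaces $\mathcal T_0(C)\otimes KU_*(BZ_C)$. Applying the boundary map, the complex kernel is contained in the sum of the images of $KU_{-1}(BC)\otimes KU_*(BZ_C)$. Now use Lemma \ref{lem:cyclic}.
\end{proof}

\subsection{Elements of order prime to $p$}

Let $\Gamma$ be a group with a homomorphism to $\{\pm1\}$. Through this it acts on $\C$ by conjugation and on finite abelian groups by inversion. Write $KR^\Gamma_*$ for equivariant $KO$-homology with coefficients in the real $\Gamma$-algebra $\C$. A character $\chi$ of a finite abelian group $A$ turns $\C\rtimes\Gamma$-modules into $C^*(A\rtimes\Gamma)$-modules. This gives maps
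\[
i_\chi:KO_*(\C\rtimes\Gamma)\to KO_*(C^*(A\rtimes\Gamma)),\qquad i_\chi:KR_*^\Gamma(X)\to KO_*^{A\rtimes\Gamma}(X),
\]
which are compatible with assembly.

For $c\in G$ of finite order let $\Gamma_c=\{\gamma\in G:\gamma c\gamma^{-1}=c^{\pm1}\}$. It maps to $\{\pm1\}$ by the exponent, trivially if $c^2=1$. Multiplication is a homomorphism $\langle c\rangle\rtimes\Gamma_c\to G$. The next lemma is a $p$-local variant of the decomposition in \cite{Lu}.

\begin{lem}\label{lem:induction}
The $\Z_{(p)}$-module $KO_*^G(\uE G)_{(p)}$ is generated by the images of $KO_*^G(E_pG)$ and of the groups $i_\chi KR_*^{\Gamma_c}(E_p\Gamma_c)$. Here $c\neq1$ has finite order prime to $p$, and $\chi$ is a character of $\langle c\rangle$.
\end{lem}

\begin{proof}
Let $c$ have order $m$ prime to $p$, and let $\chi_c$ be the character with $\chi_c(c)=\zeta_m$. As $p$ is unramified, Noether's normal basis theorem gives a polynomial $\theta_m=\sum a_kt^k\in\Z[t]$ such that the Galois conjugates of $\theta_m(\zeta_m)$ form a basis of $\Z_{(p)}[\zeta_m]$. We take $\theta_1=\theta_2=1$.

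For $m\geq3$ put $h^c=KR^{\Gamma_c}$ and $T_c=\sum a_k\,i_{\chi_c^k}$. For $m\leq2$ put $h^c=KO^{\Gamma_c}$. Let $T_c$ be the identity if $m=1$, and complexification followed by $i_1$ if $m=2$. Summing over the elements $c$ up to conjugation and inversion, and inducing to $G$, gives a transformation of $G$-homology theories
\[
T:\bigoplus_ch^c_*(X^c\times E_p\Gamma_c)_{(p)}\longrightarrow KO^G_*(X)_{(p)} .
\]
The universal space for finite cyclic subgroups has the same $KO^G$-homology as $\uE G$ \cite{BL}. It therefore suffices to show that $T$ is an isomorphism for $X=G/H$ with $H$ finite cyclic.

Write $H=H'\times H_p$, where $H_p$ is the Sylow $p$-subgroup. The source of $T$ has one summand for each pair $\{c,c^{-1}\}\subset H'$. Since $BH'$ is $p$-locally acyclic, this summand is the complex $K$-theory of $H_p$ if $c\neq c^{-1}$, and its real $K$-theory otherwise. We may check that $T$ is an isomorphism after complexification. It then becomes the map $\bigoplus_{c\in H'}R(H_p)_{(p)}\to R(H)_{(p)}$ which multiplies the summand $c$ by
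\[
u_c=\operatorname{Ind}_{\langle c\rangle}^{H'}\theta_m(\chi_c),
\]
or by $2u_c$ if $m=2$, in which case $p$ is odd.

Evaluation at a generator of each subgroup $C\subset H'$ identifies $R(H')_{(p)}$ with $\prod_C\Z_{(p)}[\zeta_{|C|}]$. The character $u_c$ vanishes outside $\langle c\rangle$. The $u_c$ with $\langle c\rangle=C$ project to a basis of the factor indexed by $C$. So the $u_c$ form a basis of $R(H')_{(p)}$, as required.
\end{proof}

\begin{lem}\label{lem:curve}
Let $C$ be cyclic of order $m\geq2$ prime to $p$. There are a finite abelian $p$-group $A$ and an action of $(C\times A)\rtimes\{\pm1\}$ on a closed spin $8$-manifold $S$, lifted to the spin structure, with the following properties. The group $C$ acts freely outside a finite set, and the $A$-isotypical parts of the complexified index generate $R(C)$ additively.
\end{lem}

\begin{proof}
Let $q>2m$ be a power of $p$, and let $\Sigma$ be the smooth projective model of $y^m=x^q-1$. It has genus $\gamma=(m-1)(q-1)/2$ and a single point $\infty$ at infinity, where $x$ and $y$ have poles of orders $m$ and $q$. The form $\varpi=dx/y^{m-1}$ has divisor $(2\gamma-2)\infty$, so $\mathcal O((\gamma-1)\infty)$ is a spin structure. Let $(w,z)\in\mu_{2q}\times\mu_{2m}$ multiply $x$, $y$ and $\varpi^{1/2}$ by $w^2$, $z^2$ and $wz$.

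The holomorphic spinors have the basis $x^iy^k\varpi^{1/2}$ with $mi+qk\leq\gamma-1$. By Serre duality the equivariant index is
\[
\sum(w^az^b-w^{-a}z^{-b}),\qquad a,b>0\text{ odd},\quad a/q+b/m<1 .
\]
The characters $w^a$ with $a$ odd and $|a|<q$ are distinct on the Sylow $p$-subgroup $A_1$ of $\mu_{2q}$. For $a>0$ the coefficient of $w^a$ is $\sum_{b<m(1-a/q)}z^b$, and similarly for $a<0$. As $q>2m$, the differences of consecutive coefficients give every $z^b$ with $b$ odd and $|b|<m$.

Put $S=\Sigma^4$ and $A=A_1^4$. The diagonal action of $\mu_{2m}$ on the spin structure factors through $C=\mu_{2m}/\pm1$, whose nontrivial elements have finitely many fixed points. Every character of $C$ is a product of four of the $z^b$ above, which gives the claim about the index.

Finally, $\Sigma$ and its spin structure are defined over $\mathbb R$, and complex conjugation inverts $w$ and $z$. Conjugation on $\C^4$ has four eigenvalues $-1$, so it lifts to an involution in $\mathrm{Spin}(8)$. Hence the action extends to the semidirect product.
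\end{proof}

\begin{prop}\label{prop:modp}
For any group $G$ and any $x\in KO^G_n(\uE G)$, we have $\beta^j\mu(x)\in I^{d}_{n+8j}(G)+p\,KO_{n+8j}(C^*G)$ if $d\geq22$ and $j$ is large.
\end{prop}

\begin{proof}
It suffices to treat the generators in Lemma \ref{lem:induction}. For those coming from $E_pG$, use Proposition \ref{prop:ppart} and Lemma \ref{lem:join}.

Now let $C=\langle c\rangle\neq1$ and $\Gamma=\Gamma_c$. Let $v\in KO_n(\C\rtimes\Gamma)$ be the assembly of a class in $KR_n^\Gamma(E_p\Gamma)$. Take $A$ and $S$ from Lemma \ref{lem:curve}, let $\rho$ be the index of $S$, and put $\Delta=(C\times A)\rtimes\Gamma$.

Let $\psi$ be a character of $A$. The group $A\rtimes\Gamma=\Delta/C$ acts on $E_p\Gamma$ with finite $p$-groups as stabilisers, so Proposition \ref{prop:ppart} applies to $i_\psi v$. By Lemma \ref{lem:flat}, the class $\beta^j\rho\otimes i_\psi v$ then lies in $I^{16}_*(\Delta)$ modulo $p$, for large $j$.

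Let $n_\kappa$ be the multiplicity of a character $\kappa$ of $C\times A$ in $\rho_\C$. The generator of $\{\pm1\}$, composed with complex conjugation, is a real structure on each weight space of $\rho_\C$. Choosing real bases of these spaces shows that
\[
\rho\otimes i_\psi v=\sum_\kappa n_\kappa\,i_{\kappa\psi}v .
\]
The projection $\Delta\to C\rtimes\Gamma$ kills the terms for which $\kappa\psi$ is nontrivial on $A$. It leaves $\sum_\chi n_{\chi\bar\psi}\,i_\chi v$, where $\chi$ runs over the characters of $C$. As $\psi$ varies, the elements $\sum_\chi n_{\chi\bar\psi}\,\chi$ generate $R(C)$. Hence each $\beta^ji_\chi v$ lies in $I_*^{16}(C\rtimes\Gamma)$ modulo $p$. Now map to $G$ and apply Lemma \ref{lem:join} with $e=d-16$.
\end{proof}

\subsection{Finishing the proof}

Let $x\in KO^G_n(\uE G)$. Since $G$ is finitely generated, $x$ comes from a connected, proper and cocompact $G$-simplicial complex $X$. After subdividing, we may assume that stabilisers fix simplices pointwise.

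Leary \cite{Le} constructs a locally CAT(0) cube complex $T(X)$ and a map $T(X)\to X$, naturally with respect to inclusions and automorphisms. It is glued from finite pieces over the simplices, and the map is a homology equivalence over every subcomplex. So $G$ acts properly and cocompactly on $T(X)$, and induction over orbits of simplices gives $KO_*^G(T(X))\cong KO_*^G(X)$.

Let $\Gamma\to G$ be the group of lifts of elements of $G$ to the universal cover of $T(X)$. This cover is a CAT(0) cube complex and a cocompact model for $\uE\Gamma$. Hence $KO_n^\Gamma(\uE\Gamma)\cong KO^G_n(X)$ is finitely generated, and $x$ comes from it. The group $\Gamma$ has the Haagerup property \cite{NR}. So its assembly map, with the maximal completion, is an isomorphism; see \cite{HK}, and \cite{Sc} for the real case.

Let $J\subset KO_n(C^*\Gamma)$ be the subgroup of all $v$ such that $\beta^jv\in I^d_{n+8j}(\Gamma)$ for all large $j$. By Proposition \ref{prop:modp}, the finitely generated group $KO_n(C^*\Gamma)/J$ is $p$-divisible for every $p$, so it is zero. Therefore $\beta^j\mu(x)\in I^d_{n+8j}(G)$ for all large $j$. Lemma \ref{lem:transplant} completes the proof of Theorem \ref{thm:A}.\qed

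\section{Free abelian groups}\label{sec:torus}

\subsection{Inserting a neck}

\begin{lem}\label{lem:neck}
Let $(Y,g)$ be a closed oriented psc manifold of dimension at most $11$, and let $\alpha\in H^1(Y;\Z)$. There is a psc hypersurface $(\Sigma,g_\Sigma)$ dual to $\alpha$ with the following property. For every $\ell$, the metric $g$ is isotopic through psc metrics to one which equals $g_\Sigma+ds^2$ on a neighbourhood $\Sigma\times[-\ell,\ell]$.
\end{lem}

\begin{proof}
If $\dim Y\leq2$ then $\alpha=0$, and we take $\Sigma=\emptyset$. Otherwise, after a small perturbation of $g$, the dual of $\alpha$ is represented by disjoint smooth two-sided stable minimal hypersurfaces with multiplicities \cite{CMSW}. It suffices to produce a neck around each such hypersurface $\Sigma$, since multiplicities can then be replaced by parallel copies.

Let $r=\dim\Sigma\geq2$ and let $\phi>0$ be a first eigenfunction of the stability operator. Near $\Sigma$ choose coordinates with $g=g_t+\phi_t^2dt^2$ and $\phi_0=\phi$. Let $H_t$ be the mean curvature of the level sets, and put $\sigma_t=\scal(g_t)-2\Delta_{g_t}\phi_t/\phi_t$. Stability and the Gauss equation give $\sigma_0\geq\scal(g)>0$. For a function $\chi(t)$ with values in $(0,1]$ we have
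\[
\scal(g_t+\chi^{-1}\phi_t^2dt^2)=(1-\chi)\sigma_t+\chi\scal(g)-\chi'H_t/\phi_t .
\]
Choose a logarithmic cutoff $\chi_0$ which is $0$ near $t=0$, is $1$ outside a small interval, and has $|t\chi_0'|$ small. Since $H_t=O(t)$, the functions $\chi=\epsilon^2+(1-\epsilon^2)\chi_0$ for $0<\epsilon\leq1$ give a path of psc metrics starting at $g$.

In the coordinate $s=t/\epsilon$ these metrics converge smoothly on $|s|\leq2$, as $\epsilon\to0$, to the psc metric $g_0+\phi^2ds^2$. A small further isotopy makes the metric equal to this limit on $|s|\leq1$. This part is invariant in $s$, so it can be lengthened at will by an isotopy.

Finally consider $G_\tau=\phi^{2\tau/(r-1)}g_0+\phi^{2(1-\tau)}ds^2$ for $\tau\in[0,1]$. We have
\[
\phi^{2\tau/(r-1)}\scal(G_\tau)=\sigma_0+\tfrac r{r-1}\,\tau(2-\tau)\,|d\log\phi|^2>0 .
\]
Replace $G_0$ by $G_{u\tau(s)}$ for $u\in[0,1]$, where $\tau(s)$ is a slowly varying bump function. This is a psc isotopy. It ends with the product metric $G_1$ on the middle of the neck, which can again be lengthened.
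\end{proof}

\subsection{Proof of Theorem \ref{thm:D}}

The map $\pi_i\M_4\to KO_i$ is onto for $i\geq4$ by Corollary \ref{cor:lift}, and for $0\leq i\leq3$ because $\M_4$ receives the unit map. As $\Sigma^\infty T^N_+$ is a wedge of spheres, the first assertion follows from \eqref{eq:Psi}.

For the second, let $R_n(Z)$ be Stolz's bordism group of compact spin $n$-manifolds over $Z$ with a psc metric on the boundary. The index is a homomorphism $R_n(BG)\to KO_n(C^*G)$, natural in $G$ \cite{PS}. We first check that its image contains $\im_n(W,h_0)$.

By doubling we may assume that $W$ is closed. We use the spectral flow theorem; see \cite{Bu}, \cite[\S8]{ERW2} and \cite[\S3.6]{BERW}. It says that, up to sign, the map $\pi_k\Rp(W)\to\pi_{k-1}\Rp(W\times S^1)$ which turns loops of metrics into slowly varying metrics preserves the index difference. It also says that the index difference of two metrics is the index of the cylinder between them. Applying the first statement $k$ times and then the second gives the claim.

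Next we show that, for $n\leq12$, the group $R_n(Z\times S^1)$ is generated by $R_n(Z)$ and $R_{n-1}(Z)\times S^1$. Let $X$ be a cycle, and let $\varphi:X\to S^1$ be its map to the second factor. Apply Lemma \ref{lem:neck} to $\partial X$; this does not change the bordism class. After a homotopy, $\varphi$ collapses a collar $X'\times[-1,1]$ of a hypersurface $X'$ with $\partial X'=\Sigma$ onto the circle, and is constant elsewhere.

Remove $X'\times D$ from $X\times[0,1]$, where $D$ is an open disc in $[-1,1]\times[0,1]$. The map $\varphi$ extends over the complement so that it is constant on $X\times\{1\}$ and has degree $\pm1$ on $\partial D$. Choose a metric on the punctured rectangle which is Euclidean near the outer boundary and collared at $\partial D$. After scaling it up, its product with $g_\Sigma$ is psc. Since the neck is arbitrarily long, we obtain a collared psc metric on $(\partial X\times[0,1])\setminus(\Sigma\times D)$. Thus $[X,\varphi]=[X,\mathrm{const}]\pm[X'\times S^1]$, as required.

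By induction on $N$, the group $R_n(T^N)$ is generated by cycles over coordinate subtori of dimension at most $n$. By naturality their indices lie in the sum of the terms with $|I|\leq n$. The last assertion follows because $KO_{-1}=KO_{-2}=KO_{-3}=0$ and $KO_{-4}=\Z$.\qed

\begin{thebibliography}{99}
\bibitem{BZ} N. B\'arcenas and R. Zeidler, \emph{Positive scalar curvature and low-degree group homology}, Ann. K-Theory 3 (2018).
\bibitem{BL} A. Bartels and W. L\"uck, \emph{Induction theorems and isomorphism conjectures for $K$- and $L$-theory}, Forum Math. 19 (2007).
\bibitem{Be} J. C. Becker, \emph{Characteristic classes and $K$-theory}, Lecture Notes in Math. 428 (1974).
\bibitem{BERW} B. Botvinnik, J. Ebert and O. Randal-Williams, \emph{Infinite loop spaces and positive scalar curvature}, Invent. Math. 209 (2017).
\bibitem{BG} B. Botvinnik and P. Gilkey, \emph{The eta invariant and metrics of positive scalar curvature}, Math. Ann. 302 (1995).
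\bibitem{BGS} B. Botvinnik, P. Gilkey and S. Stolz, \emph{The Gromov--Lawson--Rosenberg conjecture for groups with periodic cohomology}, J. Differential Geom. 46 (1997).
\bibitem{BK} B. Botvinnik and D. Kazaras, \emph{Minimal hypersurfaces and bordism of positive scalar curvature metrics}, arXiv:1609.09142.
\bibitem{Bu} L. Buggisch, \emph{The spectral flow theorem for families of twisted Dirac operators}, PhD thesis, Universit\"at M\"unster.
\bibitem{CMSW} O. Chodosh, C. Mantoulidis, F. Schulze and Z. Wang, \emph{Generic regularity for minimizing hypersurfaces in dimension 11}, arXiv:2506.12852.
\bibitem{DL} J. Davis and W. L\"uck, \emph{Spaces over a category and assembly maps in isomorphism conjectures in $K$- and $L$-theory}, $K$-Theory 15 (1998).
\bibitem{ERW1} J. Ebert and O. Randal-Williams, \emph{Infinite loop spaces and positive scalar curvature in the presence of a fundamental group}, Geom. Topol. 23 (2019). Numbering as in the 2017 version of arXiv:1711.11363.
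\bibitem{ERW2} J. Ebert and O. Randal-Williams, \emph{The positive scalar curvature cobordism category}, Duke Math. J. 171 (2022).
\bibitem{FH} G. Frenck and T. Hertl, \emph{The concordance space of positive scalar curvature metrics}, arXiv:2612.37312.
\bibitem{GRW} S. Galatius and O. Randal-Williams, \emph{Homological stability for moduli spaces of high dimensional manifolds. II}, Ann. of Math. 186 (2017).
\bibitem{Gr} J. Greenlees, \emph{$K$-homology of universal spaces and local cohomology of the representation ring}, Topology 32 (1993).
\bibitem{HK} N. Higson and G. Kasparov, \emph{$E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. 144 (2001).
\bibitem{Le} I. Leary, \emph{A metric Kan--Thurston theorem}, J. Topol. 6 (2013).
\bibitem{Lu} W. L\"uck, \emph{The relation between the Baum--Connes conjecture and the trace conjecture}, Invent. Math. 149 (2002).
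\bibitem{MWXYZ} Q. Ma, J. Wang, Z. Xie, G. Yu and B. Zhu, \emph{Positive scalar curvature and higher $\widehat A$-genera}, arXiv:2612.11678.
\bibitem{MS} I. Madsen and C. Schlichtkrull, \emph{The circle transfer and $K$-theory}, Contemp. Math. 258 (2000).
\bibitem{NR} G. Niblo and L. Reeves, \emph{Groups acting on CAT(0) cube complexes}, Geom. Topol. 1 (1997).
\bibitem{Pe} N. Perlmutter, \emph{Parametrized Morse theory and positive scalar curvature}, arXiv:1705.02754.
\bibitem{PS} P. Piazza and T. Schick, \emph{Rho-classes, index theory and Stolz' positive scalar curvature sequence}, J. Topol. 7 (2014).
\bibitem{Sc} T. Schick, \emph{Real versus complex $K$-theory using Kasparov's bivariant $KK$-theory}, Algebr. Geom. Topol. 4 (2004).
\bibitem{SY} R. Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. 28 (1979).
\bibitem{Se} G. Segal, \emph{The stable homotopy of complex projective space}, Quart. J. Math. 24 (1973).
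\bibitem{Ste} G. Stevens, \emph{The cuspidal group and special values of $L$-functions}, Trans. Amer. Math. Soc. 291 (1985).
\bibitem{St} S. Stolz, \emph{Manifolds of positive scalar curvature}, ICTP Lect. Notes 9 (2002).
\bibitem{Wa} L. Washington, \emph{Introduction to cyclotomic fields}, 2nd ed., Springer, 1997.
\bibitem{XYZ} Z. Xie, G. Yu and R. Zeidler, \emph{On the range of the relative higher index and the higher rho-invariant for positive scalar curvature}, arXiv:1712.03722.
\end{thebibliography}

\end{document}
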